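\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[a4paper]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ind}{ind}

\newtheorem{lem}{Lemma}
\newtheorem{teo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{ex}{Example}
\newtheorem{rem}{Remark}
\newtheorem{nota}{Notations}

\begin{document}
\title{Open contact three-manifolds with symplectomorphic symplectizations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that an open contact $3$-manifold is not determined by its symplectization, even if it is tight, convex at infinity and of known diffeomorphism type. We classify the symplectizations of increasing unions of contact handlebodies, and deduce that the standard $\R^4$ is the symplectization of uncountably many pairwise non-homeomorphic contact manifolds. The same holds for the symplectization of any closed contact $3$-manifold with one point removed.
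\end{abstract}
\tableofcontents

\section{Introduction}

The objects studied here are the symplectizations $SM=(\R\times M,d(e^t\alpha))$ of cooriented contact $3$-manifolds $(M,\xi=\ker\alpha)$. The Liouville form $e^t\alpha$ recovers $(M,\xi)$. The \emph{symplectization question}, see \cite[p.~239]{CE}, asks whether the symplectic form alone does.

Our aim is to answer this question in the negative for open manifolds of dimension $3$. In dimension at least $5$, Courte \cite{C1,C2} found closed counterexamples by means of flexible Weinstein $h$-cobordisms, a tool which is not available in dimension $3$. There, the results we know of all point towards rigidity. Eliashberg \cite{E} distinguished open contact solid tori by an invariant of their symplectizations. Recently Iida proved that closed contact $3$-manifolds are determined by their symplectizations within the class of overtwisted structures \cite{I1}, and on several families of $L$-spaces \cite{I2}. To our knowledge, the examples below are the first three-dimensional counterexamples. We stress that they are all non-compact: we do not settle the question for closed $3$-manifolds. Theorem \ref{teo:point} shows however that the answer becomes negative for every closed contact $3$-manifold as soon as one point is removed.\\

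Let us first compare our construction with that of Courte. An $h$-cobordism gives a symplectomorphism which respects the two ends of the $\R$-factor. Ours make no attempt to do so. The building blocks are the \emph{contact handlebodies} $H_F=(F\times\R,dz+\beta)$, where $(F,\beta)$ is a complete Weinstein surface of finite type (Section \ref{sec:handle}). A contact handlebody retracts onto a Legendrian graph, and it remembers the ribbon structure of this graph. An inclusion of one handlebody in another remembers how the graph is knotted. In the symplectization the graph has codimension $3$, and both pieces of information are lost.\\

\noindent\textbf{Classification:}
We say that a contact $3$-manifold is \emph{exhausted by handlebodies} if it is the union of an increasing sequence of open subsets, each contactomorphic to a contact handlebody.

\begin{teo}\label{teo:class}
Let $(M,\xi)$ and $(M',\xi')$ be exhausted by handlebodies. The following are equivalent:
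\begin{enumerate}
\item $SM$ and $SM'$ are symplectomorphic,
\item there is a homotopy equivalence $f:M\to M'$ with $f^*c_1(\xi')=c_1(\xi)$,
\item there is an exact symplectomorphism $SM\to SM'$ which, over some open ball of $M$, is the lift of a contact embedding.
\end{enumerate}
\end{teo}

\noindent\textbf{Convex ends:}
The first application gives counterexamples on a fixed smooth manifold.

\begin{teo}\label{teo:convex}
\begin{enumerate}
\item For $g\geq2$, the open handlebody of genus $g$ carries $\lfloor g/2\rfloor+1$ pairwise non-contactomorphic, universally tight contact structures whose symplectizations are exact symplectomorphic. Each is the interior of a compact contact manifold with convex boundary.
\item There is an open $3$-manifold carrying uncountably many pairwise non-contactomorphic tight contact structures whose symplectizations are exact symplectomorphic.
\end{enumerate}
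In both cases the contact structures are homotopic as plane fields.
\end{teo}

\noindent\textbf{Behaviour under connected sum:}
Condition 3 of Theorem \ref{teo:class} allows us to graft the construction onto any contact manifold. Applied to contractible manifolds, it shows that the symplectization does not even determine the topology.

\begin{teo}\label{teo:point}
There are uncountably many pairwise non-homeomorphic, contractible, tight contact $3$-manifolds whose symplectization is symplectomorphic to the standard $\R^4$. More generally, for every closed connected contact $3$-manifold $Y$, there are uncountably many pairwise non-homeomorphic contact $3$-manifolds whose symplectization is exact symplectomorphic to $S(Y\setminus\{pt\})$.
\end{teo}

This is a symplectic counterpart of the results of Glimm \cite{Gl} and McMillan \cite{M1,M2} on contractible open $3$-manifolds whose product with $\R$ is $\R^4$.\\

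Several ideas in the proofs are classical. It is well known that the symplectization of a contactization is a stabilized Liouville manifold. The symplectomorphisms in the first part of Theorem \ref{teo:convex} could be deduced from this fact and the flexibility of subcritical Weinstein structures \cite{Ci,CE}. Proposition \ref{prop:flex} is a version of Gromov's $h$-principle for subcritical isotropic embeddings \cite{Gr}, relative to a non-compact set, and we prove it directly. Conjugation by Liouville flows and the back-and-forth construction of symplectomorphisms go back to Eliashberg and Gromov \cite{EG}. Our examples are told apart by an inequality of Giroux \cite{Gi}, in the spirit of Tripp's invariants of ends \cite{T}, and by the argument of McMillan \cite{M2}.

\section{Background}

\subsection{Geometric set-up}

Contact manifolds are connected, cooriented and $3$-dimensional. The contact embeddings we construct preserve coorientations, while the obstructions of Sections \ref{sec:convex} and \ref{sec:contr} apply to all contactomorphisms.

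We write $\la=e^t\alpha$ for the Liouville form of $SM$. The pair $(SM,\la)$ is canonically independent of $\alpha$. Indeed, a contact embedding $j:M\to M'$ with $j^*\alpha'=e^u\alpha$ has a \emph{lift}
\[
Sj:SM\to SM',\qquad Sj(t,x)=(t-u(x),j(x)),
\]
which preserves the Liouville forms. A symplectic embedding $e$ is \emph{exact} if $e^*\la'-\la$ is exact.

We use two standard facts from \cite[Sections 2.5 and 2.6]{Ge}.
\begin{itemize}
\item \emph{Legendrian neighborhood theorem.} A diffeomorphism between compact Legendrian curves extends to a contactomorphism between neighborhoods. For arcs, the extension can be chosen to agree with one already given near the endpoints.
\item \emph{Contact disc theorem.} Two coorientation-preserving contact embeddings of the standard $\R^3$ in a connected contact manifold agree on any prescribed compact set, after composing one of them with a contactomorphism of the target.
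\end{itemize}

\subsection{Contact handlebodies}\label{sec:handle}

Attach $g\geq0$ Weinstein $1$-handles to a disc with Liouville form $\frac12(xdy-ydx)$, and let $(F,\beta)$ be the completion. The interior of every compact connected oriented surface with non-empty boundary arises in this way. The Liouville field $Z$ is complete. It is gradient-like for an exhausting Morse function $\rho\geq0$ with one minimum and $g$ saddles, and we assume that all critical values are less than $1$. The skeleton $\Gamma\subset F$ is a wedge of $g$ circles on which $\beta$ vanishes.

\begin{defi}
The \emph{contact handlebody} of genus $g$ associated to $F$ is $H_F=F\times\R$, with the contact form $\alpha=dz+\beta$.
\end{defi}

The universal cover of $F$ is a plane, and its compact subsets embed symplectically in $\R^2$ by Moser's theorem. So compact subsets of the universal cover of $H_F$ embed in the standard $\R^3$, and $H_F$ is universally tight. In particular, a manifold exhausted by handlebodies is tight.

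The vector field $v=Z+z\partial_z$ satisfies $L_v\alpha=\alpha$ and $\alpha(v)=z$. We denote its flow by $\delta^s$, and identify $\Gamma$ with the Legendrian graph $\Gamma\times\{0\}$. The set
\[
N_F=\{\rho+z^2\leq1\}
\]
is a compact handlebody of genus $g$ with spine $\Gamma$. The field $v$ points strictly outwards along $\partial N_F$, and
\[
\bigcap_{s}\delta^s(N_F)=\Gamma,\qquad\bigcup_s\delta^s(N_F)=H_F.
\]

\begin{nota}
The minimum of $\rho$ and the trajectories of $Z$ issued from it fill a copy of $(\R^2,\frac12(xdy-ydx))$ in $F$. Hence all contact handlebodies contain a common copy of the standard $\R^3$, which $\Gamma$ meets in $2g$ horizontal rays. We denote by $B_r$ the closed Euclidean ball of radius $r$ in this copy. The set $\Gamma\setminus\Int B_r$ consists of $g$ disjoint Legendrian arcs. A contact embedding $H_F\to H_{F'}$ is called \emph{based} if it is the identity near $B_3$.
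\end{nota}

\begin{ex}\label{ex:R4}
For $g=0$ we get the standard $\R^3$. The map $(t,x,y,z)\mapsto(e^{t/2}x,e^{t/2}y,t,e^tz)$ is a symplectomorphism from $S\R^3$ to the standard $\R^4$.
\end{ex}

\subsection{Formal data}\label{sec:formal}

Let $\xi^\times$ be the complement of the zero section in $\xi$. We set
\[
\Pi(M)=\pi_1(\xi^\times),
\]
and let $\kappa\in\Pi(M)$ be the class of the positive loop in a fibre. This class is central, and $\Pi(M)/\langle\kappa\rangle=\pi_1(M)$. For a contact handlebody we take a fixed base point over the origin of $\R^3$. The group $\Pi(H_F)\cong\pi_1(\Gamma)\times\Z$ is finitely presented. A based embedding $j$ induces a homomorphism $j_*$ with $j_*\kappa=\kappa$.

This group can be read in the symplectization. Let $\Fr(SM)$ be the bundle of symplectic frames $(w_1,w_2,w_3,w_4)$, where $w_1$ is paired with $w_2$ and $w_3$ with $w_4$. Let $G\subset\Sp(4,\R)$ be the stabilizer of the first basis vector. The frames with $w_1=\partial_t$ form a principal $G$-subbundle. It has the same fundamental group as $\Fr(SM)$, because $\Sp(4,\R)/G=\R^4\setminus\{0\}$ is $2$-connected. For such a frame $w_3$ lies in $\R\partial_t\oplus\xi$, and its $\xi$-component defines a fibration over $\xi^\times$ with contractible fibres. We obtain an isomorphism
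\begin{equation}\label{eq:frames}
\pi_1(\Fr(SM))\cong\Pi(M),
\end{equation}
which is natural for lifts of contact embeddings since these preserve $\partial_t$.

\section{Embeddings of contact handlebodies}

\subsection{Compressing the end}

The following argument is the usual one for star-shaped domains, compare \cite{EKP}.

\begin{lem}\label{lem:compress}
Let $N\subset H_F$ be a compact neighborhood of $\Gamma$ such that $\delta^{-s}(N)\subset\Int N$ for all $s>0$. For every compact $C\subset\Int N$, there is a contactomorphism $\Int N\to H_F$ equal to the identity near $C$.
\end{lem}

\begin{proof}
Write $N_a=\delta^a(N)$. We have $N_a\subset\Int N_b$ for $a<b$, and $\Int N=\bigcup_{a<0}N_a$. Choose a sequence $a_0<a_1<\dots$ converging to $0$, with $C\subset\Int N_{a_0}$.

For $k\geq1$, let $\chi_k$ be a function equal to $0$ near $N_{a_{k-1}}$ and to $1$ near $H_F\setminus\Int N_{a_k}$. The contact vector field with Hamiltonian $\chi_kz$ equals $v$ outside a compact set, so it is complete. Its time-one map $g_k$ is the identity on $N_{a_{k-1}}$. It equals $\delta^1$ on $H_F\setminus\Int N_{a_k}$, because this set is forward invariant under $v$.

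Put $G_k=g_1\circ\dots\circ g_k$. Then $G_{k+1}=G_k$ on $N_{a_k}$, and $G_k=\delta^k$ on $H_F\setminus\Int N_{a_k}$. Thus $G_k$ maps $\Int N_{a_k}$ onto $\Int N_{a_k+k}$. These last sets exhaust $H_F$, so the limit of the $G_k$ on $\Int N$ is the required contactomorphism.
\end{proof}

\subsection{Existence of based embeddings}

\begin{lem}\label{lem:realize}
Every homomorphism $\theta:\Pi(H_F)\to\Pi(H_{F'})$ with $\theta(\kappa)=\kappa$ is induced by a based contact embedding $H_F\to H_{F'}$.
\end{lem}

\begin{proof}
Let $\gamma_1,\dots,\gamma_g$ be the arcs of $\Gamma\setminus\Int B_4$. The velocity of $\gamma_i$ is a path in $\xi^\times$. Joining its ends to the base point by fixed paths over $B_4$, we get a class $c_i\in\Pi(H_F)$. Together with $\kappa$, these classes generate $\Pi(H_F)$.

Choose disjoint embedded Legendrian arcs $\gamma_i'$ in $H_{F'}$, which coincide with $\gamma_i$ near their endpoints and are otherwise disjoint from $B_4$. They define classes $c_i'\in\Pi(H_{F'})$ in the same way. Since any arc has a $C^0$-close Legendrian approximation, we can arrange that $c_i'$ and $\theta(c_i)$ have the same image in $\pi_1(H_{F'})$. They then differ by a power of $\kappa$. A positive or negative stabilization of $\gamma_i'$ multiplies $c_i'$ by $\kappa^{\pm1}$, so we can assume $c_i'=\theta(c_i)$.

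The Legendrian neighborhood theorem gives a contact embedding $j:O\to H_{F'}$ of a neighborhood $O$ of $B_4\cup\Gamma$, which is the identity near $B_4$ and maps $\gamma_i$ to $\gamma_i'$. For $T$ large, the set $N=B_4\cup\delta^{-T}(N_F)$ lies in $O$, and it satisfies the hypothesis of Lemma \ref{lem:compress}. We get a contactomorphism $c:H_F\to\Int N$ equal to the identity near $B_3\cup\Gamma$. Then $j\circ c$ is based. It agrees with $j$ near $B_3\cup\Gamma$, which is a deformation retract of $B_4\cup\Gamma$, so it induces $\theta$.
\end{proof}

\subsection{A second Liouville field}

Let $h(t)=\frac12\tanh t$. Observe that $1-h\geq\frac12$ and $1-h-h'\geq\frac38$. On $SH_F=\R\times F\times\R$ we consider the vector field
\[
W=h(t)\,\partial_t+\big(1-h(t)\big)Z+\big(1-h(t)-h'(t)\big)z\,\partial_z,
\]
and the graph $\Gamma_0=\{0\}\times\Gamma$.

\begin{lem}\label{lem:W}
The field $W$ is complete, and its flow $\psi^s$ has the following properties:
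\begin{enumerate}
\item $(\psi^s)^*\la-e^s\la$ is exact,
\item $\psi^s(\Gamma_0)=\Gamma_0$, and for every compact set $K$ and every neighborhood $O$ of $\Gamma_0$ we have $\psi^{-s}(K)\subset O$ for $s$ large,
\item for $s\geq0$, the map $\psi^{-s}$ sends $\R\times\Int B_r$ into itself, and its restriction to this set does not depend on $F$.
\end{enumerate}
\end{lem}

\begin{proof}
Using $d\la=e^t(dt\wedge\alpha+d\beta)$, $\iota_Zd\beta=\beta$ and $\beta(Z)=0$, we compute
\[
\iota_Wd\la=e^t\big(\beta+h\,dz-(1-h-h')z\,dt\big)=\la-d\big(e^t(1-h)z\big).
\]
This gives the first property. Along a trajectory, the coordinate $t$ solves $\dot t=h(t)$, so it is defined for all times and tends to $0$ in backward time. The other two components follow $Z$ and $z\partial_z$, at speeds bounded above and below by positive constants. Completeness and the other two properties follow.
\end{proof}

\subsection{Uniqueness up to compactly supported Hamiltonian isotopy}

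\begin{nota}
We set $A=\R\times\Int B_1$, which is an open subset of every $SH_F$. We denote by $\mathcal G(SH_F)$ the group of compactly supported Hamiltonian diffeomorphisms of $SH_F$ which are the identity on $A$.
\end{nota}

\begin{prop}\label{prop:flex}
Let $j_0,j_1:H_F\to H_{F'}$ be based contact embeddings inducing the same homomorphism $\Pi(H_F)\to\Pi(H_{F'})$. For every compact $K\subset SH_F$, there is $\Phi\in\mathcal G(SH_{F'})$ such that $\Phi\circ Sj_0=Sj_1$ on $K$.
\end{prop}

Write $X=SH_F$, $X'=SH_{F'}$ and $e_k=Sj_k$. We first connect $e_0$ to $e_1$ near $\Gamma_0$.

\begin{lem}\label{lem:germ}
Under the hypothesis of Proposition \ref{prop:flex}, there are an open set $O\subset X$ containing $(\R\times\Int B_2)\cup\Gamma_0$ and a smooth family of symplectic embeddings $f_s:O\to X'$, $s\in[0,1]$, such that
\begin{enumerate}
\item $f_0=e_0$ and $f_1=e_1$ on $O$,
\item $f_s$ is the identity on $\R\times\Int B_2$,
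\item $f_s^*\la'$ has integral zero on every loop in $\Gamma_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\gamma_1,\dots,\gamma_g\subset X$ be the arcs of $\{0\}\times(\Gamma\setminus\Int B_2)$.\\

\noindent\textbf{1.} \emph{Moving the arcs.}
The arcs $e_0\circ\gamma_i$ and $e_1\circ\gamma_i$ coincide on their initial and final portions, until they have left $\R\times B_3$. They do not meet this set elsewhere, since $e_0$ and $e_1$ are injective. They are homotopic relative to their endpoints, because $j_0$ and $j_1$ induce the same map on $\pi_1$. Moreover, removing $\R\times\Int B_3$ does not change the fundamental group of $X'$.

By general position in dimension $4$, there is therefore an isotopy of disjoint embedded arcs $\gamma_{i,s}$ from $e_0\circ\gamma_i$ to $e_1\circ\gamma_i$, whose moving part stays outside $\R\times B_3$. We take it constant for $s$ near $0$ and $1$.\\

\noindent\textbf{2.} \emph{Correcting the actions.}
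Let $a_i(s)=\int_{\gamma_{i,s}}\la'$. This function vanishes near $s=0$ and $s=1$, because $e_k^*\la'=\la$ vanishes on $\Gamma_0$.

Choose a segment of $\gamma_i$ lying over $\Int B_3\setminus B_2$, with parameter $\tau$. Along it we have $t=z=0$, and its projection to the surface is radial. Choose functions $u(\tau)\geq0$ and $w(\tau)$, supported in the interior of the segment, with $\int u\,dw=1$. Choose also $\chi(s)\geq0$, vanishing near $0$ and $1$ and equal to $1$ on the support of $a_i$. We modify the segment in $\gamma_{i,s}$ by keeping its projection to the surface and setting
\[
e^t=1+R\,\chi(s)u(\tau),\qquad z=-a_i(s)w(\tau)/R.
\]
For $R$ large, the new segment still lies over $\Int B_3\setminus B_2$. The arcs remain embedded and disjoint, as one sees from their projections. Since $\beta$ vanishes on radial segments, the integral of $\la'$ changes by $\int e^tdz=-a_i(s)$. So we can assume that $\int_{\gamma_{i,s}}\la'=0$ for all $i$ and $s$.\\

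\noindent\textbf{3.} \emph{Framings.}
Let $\sigma_i$ be a symplectic frame along $\gamma_i$ whose first vector is the velocity. Its images $de_0(\sigma_i)$ and $de_1(\sigma_i)$ are paths in $\Fr(X')$ which agree near their ends. By the hypothesis and \eqref{eq:frames}, they are homotopic relative to their ends.

Taking the first vector of a frame defines a principal $G$-bundle $\Fr(X')\to TX'\setminus0$. Lift to it the homotopy given by the velocities of $\gamma_{i,s}$, starting from $de_0(\sigma_i)$ and keeping the lift constant near the ends of the arc. At $s=1$, the lift differs from $de_1(\sigma_i)$ by a loop in $G$ which is trivial in $\pi_1(\Fr(X'))$. Now $X'$ has the homotopy type of a graph, so $\pi_2(TX'\setminus0)=0$. Hence $\pi_1(G)\to\pi_1(\Fr(X'))$ is injective, and the loop is trivial in $G$.

We can thus choose the lift $\sigma_{i,s}$ so that $\sigma_{i,1}=de_1(\sigma_i)$. Sending $\sigma_i$ to $\sigma_{i,s}$ defines symplectic bundle isomorphisms $L_s$ along the arcs. They extend the derivatives of the arcs, they equal $de_k$ for $s=k\in\{0,1\}$, and they are the identity near the ends.\\

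\noindent\textbf{4.} \emph{Thickening.}
Extend the maps $\gamma_i\mapsto\gamma_{i,s}$ to a smooth family of embeddings $\tilde f_s$ of thin tubes around the arcs, with derivative $L_s$ along the arcs. We can take $\tilde f_k=e_k$ for $k=0,1$, and $\tilde f_s=\id$ over a neighborhood of the ends.

The closed form $\tilde f_s^*d\la'-d\la$ vanishes at the points of the arcs. Radial contraction of the tubes gives a primitive which also vanishes at these points. This primitive is identically zero for $s=0,1$ and over a neighborhood of the ends. On thinner tubes, Moser's argument therefore turns $\tilde f_s$ into symplectic embeddings $f_s$. It changes nothing on the arcs, near their ends, or for $s=0,1$.

We extend $f_s$ by the identity to $\R\times\Int B_2$. The extension is injective if the tubes are thin enough, because the arcs $\gamma_{i,s}$ meet $\R\times B_2$ only at their endpoints. The third property follows from step 2.
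\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flex}]
Let $\psi^s$ and $\psi'^s$ be the flows of Lemma \ref{lem:W} on $X$ and $X'$. Choose $m$ so large that $B_1\subset\Int\delta^m(N_F)$ and $K\subset(-m,m)\times\Int\delta^m(N_F)$, and put
\[
\Omega=\big((-m,m)\times\Int\delta^m(N_F)\big)\cup A.
\]
The inclusion of $\Gamma_0$ in this open set is a homotopy equivalence. By the second and third properties in Lemma \ref{lem:W}, there is $T>0$ with $\psi^{-T}(\Omega)\subset O$. Consider the following three paths of embeddings $\Omega\to X'$:
\begin{alignat*}{2}
&\psi'^{s}\circ e_0\circ\psi^{-s},&\qquad& s\in[0,T],\\
&\psi'^{T}\circ f_s\circ\psi^{-T},&& s\in[0,1],\\
&\psi'^{T-s}\circ e_1\circ\psi^{s-T},&& s\in[0,T].
\end{alignat*}
After reparametrization, their concatenation is a smooth path $E_s$ of symplectic embeddings from $e_0|_\Omega$ to $e_1|_\Omega$. Each $E_s$ is the identity on $A$, by the third property in Lemma \ref{lem:W}. By the first two properties and Lemma \ref{lem:germ}, the form $E_s^*\la'$ has integral zero on all loops in $\Gamma_0$. So $E_s^*\la'-\la$ is exact on $\Omega$.

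It follows that the path $E_s$ is generated by Hamiltonian functions $k_s:E_s(\Omega)\to\R$. They are constant on the connected set $A$, and we normalize them to vanish there. Let $\eta$ be a function with compact support in $\Omega$, equal to $1$ near $K$. The functions $(\eta\circ E_s^{-1})\,k_s$ extend by zero to a compactly supported Hamiltonian on $X'$ which vanishes on $A$. Its flow carries $e_0|_K$ to $e_1|_K$.
\end{proof}

\section{Classification of the symplectizations}

In Theorem \ref{teo:class}, it is clear that condition 3 implies condition 1. Condition 1 implies condition 2 because $SM$ retracts onto $M$ and has first Chern class $c_1(\xi)$. In the next two subsections we assume condition 2 and prove condition 3.

\subsection{Intertwining maps}

Write $M=\bigcup U_i$ and $M'=\bigcup U_i'$ as increasing unions of contact handlebodies. By the contact disc theorem, we can choose the identifications $U_i\cong H_{F_i}$ so that all inclusions $U_1\to U_i$ are the identity on $B_4$. Then all inclusions $U_i\to U_{i+1}$ are based. We do the same for $M'$.

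\begin{lem}\label{lem:inter}
After passing to subsequences, there are based contact embeddings $p_i:U_i\to U_i'$ and $q_i:U_i'\to U_{i+1}$ such that $q_i\circ p_i$ and $p_{i+1}\circ q_i$ induce the same homomorphisms on $\Pi$ as the inclusions.
\end{lem}

\begin{proof}
Oriented plane bundles are classified by $c_1$, so the homotopy equivalence $f$ is covered by an isomorphism $\xi\cong f^*\xi'$. This gives an isomorphism $\Theta:\Pi(M)\to\Pi(M')$ with $\Theta(\kappa)=\kappa$.

The groups $\Pi(M)$ and $\Pi(M')$ are the direct limits of the finitely presented groups $\Pi(U_i)$ and $\Pi(U_i')$. A homomorphism from a finitely presented group to a direct limit factors through a finite stage, and two factorizations agree at a later stage. Apply this alternately to $\Theta$ and $\Theta^{-1}$. After passing to subsequences, we obtain homomorphisms
\[
\Pi(U_1)\to\Pi(U_1')\to\Pi(U_2)\to\Pi(U_2')\to\cdots
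\]
which preserve $\kappa$, and such that the composition of two consecutive ones is induced by the inclusion. Lemma \ref{lem:realize} realizes each of them by a based embedding.
\end{proof}

\subsection{Proof of Theorem \ref{teo:class}}

Put $X_i=SU_i$ and $X_i'=SU_i'$. We construct by induction compact sets $K_i\subset X_i$ and $K_i'\subset X_i'$, and embeddings
\[
P_i=\Phi_i'\circ Sp_i:X_i\to X_i',\qquad Q_i=\Phi_{i+1}\circ Sq_i:X_i'\to X_{i+1},
\]
with $\Phi_i'\in\mathcal G(X_i')$ and $\Phi_{i+1}\in\mathcal G(X_{i+1})$, such that
\begin{alignat}{2}
&Q_i\circ P_i=\id\ \text{ on }K_i,&\qquad&P_i(K_i)\subset K_i',\label{eq:one}\\
&P_{i+1}\circ Q_i=\id\ \text{ on }K_i',&&Q_i(K_i')\subset K_{i+1}.\label{eq:two}
\end{alignat}

Start with $P_1=Sp_1$. Assume that $P_i$ is defined, and let $K_i\subset X_i$ be any compact set, containing $Q_{i-1}(K_{i-1}')$ if $i>1$. The map $Sq_i\circ\Phi_i'\circ(Sq_i)^{-1}$ extends by the identity to an element $\Xi\in\mathcal G(X_{i+1})$, and
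\[
Sq_i\circ P_i=\Xi\circ S(q_i\circ p_i).
\]
By Lemma \ref{lem:inter} and Proposition \ref{prop:flex}, there is $\Phi\in\mathcal G(X_{i+1})$ such that $\Phi\circ S(q_i\circ p_i)$ is the inclusion on $K_i$. We set $\Phi_{i+1}=\Phi\circ\Xi^{-1}$, and we take for $K_i'$ any compact set containing $P_i(K_i)$. This gives \eqref{eq:one}. The same argument, with the roles of $M$ and $M'$ exchanged, gives $P_{i+1}$ and \eqref{eq:two}.

At each step the compact sets can be taken as large as we like. So we can arrange that the interiors of the $K_i$ cover $SM$, and that those of the $K_i'$ cover $SM'$. By \eqref{eq:one} and \eqref{eq:two}, both sequences of compact sets are increasing, and on $K_i$ we have
\[
P_{i+1}=P_{i+1}\circ Q_i\circ P_i=P_i.
\]
Similarly $Q_{i+1}=Q_i$ on $K_i'$. The limits $\Psi:SM\to SM'$ of the $P_i$ and $\Psi':SM'\to SM$ of the $Q_i$ are thus well defined, symplectic, and inverse to each other.

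Every loop in $SM$ lies in some $K_i$, and $P_i$ is exact, so $\Psi$ is exact. Finally every $P_i$ is the identity on $A=\R\times\Int B_1$, and hence so is $\Psi$. \qed

\subsection{Connected sums}

\begin{coro}\label{coro:sum}
If $M$ and $M'$ satisfy the conditions of Theorem \ref{teo:class}, then $S(Y\#M)$ and $S(Y\#M')$ are exact symplectomorphic for every contact $3$-manifold $Y$.
\end{coro}

\begin{proof}
Form both contact connected sums in the same way inside $\Int B_{1/2}$. Then $Y\#M$ is covered by the open sets $Y\#\Int B_1$ and $M\setminus B_{1/2}$, and similarly for $M'$. Take the identity over the first set and $\Psi$ over the second. They agree over the intersection. The form $\Psi^*\la'-\la$ has a primitive vanishing on $A$, which extends by zero, so the resulting symplectomorphism is exact.
\end{proof}

\begin{rem}\label{rem:infinite}
This symplectomorphism and its primitive are trivial over the summand $Y$. The corollary therefore applies to infinitely many summands at once, attached along a locally finite family of disjoint balls in $Y$.
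\end{rem}

\section{Manifolds with convex ends}\label{sec:convex}

\subsection{Invariance of the dividing set}

Let $\Sigma$ be a closed connected oriented surface of genus at least $2$. Consider a tight $\R$-invariant contact structure on $\Sigma\times\R$. Its \emph{dividing set} $D\subset\Sigma$ is the multicurve along which the $\R$-direction is tangent to the contact planes. By tightness, $D$ has no contractible component. We write $i(D,c)$ for the geometric intersection number of $D$ with a curve $c$.

We use the semi-local Bennequin inequality of Giroux \cite[Proposition 4.17]{Gi}:

\begin{quote}
Let $c\subset\Sigma\times\{0\}$ be an essential simple closed curve. If an isotopy of $\Sigma\times\R$ carries $(\Sigma\times\{0\},c)$ to a pair $(S,L)$ with $L$ Legendrian, then the twisting of the contact planes along $L$ relative to $S$ is at most $-\frac12i(D,c)$. Equality holds for some isotopy.
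\end{quote}

We say that an end of a contact manifold is \emph{convex of type $(\Sigma,D)$} if it has a closed neighborhood contactomorphic to $\Sigma\times[0,\infty)$ with such a contact structure.

\begin{prop}\label{prop:end}
If an end is convex of types $(\Sigma,D)$ and $(\Sigma',D')$, then these pairs are diffeomorphic.
\end{prop}

\begin{proof}
Let $E_a=\Sigma\times[a,\infty)$ and $E_a'=\Sigma'\times[a,\infty)$ be the two corresponding families of neighborhoods of the end. Every member of one family contains a member of the other, and the inclusions within a family are homotopy equivalences. So for $a$ large the inclusion $E_a\subset E_0'$ induces an isomorphism on $\pi_1$. Up to conjugation, this isomorphism is induced by a diffeomorphism $\mu:\Sigma\to\Sigma'$. Exchanging the two families replaces $\mu$ by $\mu^{-1}$.

Let $c\subset\Sigma$ be an essential simple closed curve. Take a pair $(S,L)$ realizing equality in Giroux's inequality, and translate it into $E_a\subset E_0'$. Then $S$ is a closed incompressible surface in $\Sigma'\times\R$, so it is isotopic to $\Sigma'\times\{0\}$ by \cite[Corollary 3.2]{W}. This isotopy takes $L$ to a curve homotopic to $\mu(c)$. The inequality for $\Sigma'$ gives
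\[
-\tfrac12i(D,c)\leq-\tfrac12i(D',\mu(c)).
\]
By symmetry equality holds. So $D$ and $\mu^{-1}(D')$ have the same intersection number with every essential simple closed curve, and they are isotopic \cite[Expos\'e 4]{FLP}.
\end{proof}

\subsection{Proof of Theorem \ref{teo:convex}}

\noindent\textbf{1.}
For $0\leq k\leq\lfloor g/2\rfloor$, let $F_{g,k}$ be a surface as in Section \ref{sec:handle}, of genus $k$ and with $g+1-2k$ ends. Write $H_{g,k}$ for its contact handlebody. For fixed $g$, these are all diffeomorphic to the open handlebody of genus $g$, by orientation-preserving diffeomorphisms which we can take to be the identity near $B_1$. The handlebody retracts onto the union of $B_1$ and $g$ arcs. Hence the contact structures are homotopic as plane fields, relative to $B_1$, and their Chern classes vanish. By Theorem \ref{teo:class}, their symplectizations are exact symplectomorphic.

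Let $F=F_{g,k}$. By Lemma \ref{lem:compress}, $H_F$ is contactomorphic to the interior of $N_F$, whose boundary is convex since it is transverse to $v$. The flow of $v$ identifies $H_F\setminus\Gamma$ with $\partial N_F\times\R$. As $\alpha(v)=z$, the dividing set is $\{\rho=1,\ z=0\}$, and it has $g+1-2k$ components. By Proposition \ref{prop:end}, the manifolds $H_{g,k}$ are pairwise non-contactomorphic.\\

\noindent\textbf{2.}
For a sequence $\epsilon=(\epsilon_g)_{g\geq2}$ with values in $\{0,1\}$, let $V_\epsilon$ be the connected sum of the standard $\R^3$ with all the $H_{g,\epsilon_g}$, along a fixed locally finite family of balls. By the first part, the $V_\epsilon$ are diffeomorphic and their plane fields are homotopic. They are tight, because finite connected sums of tight manifolds are tight \cite{Co}. By Remark \ref{rem:infinite}, their symplectizations are exact symplectomorphic.

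The isolated ends of $V_\epsilon$ are those of the summands $H_{g,\epsilon_g}$. There is exactly one of each genus $g\geq2$, and its dividing set has $g+1-2\epsilon_g$ components. By Proposition \ref{prop:end}, the contactomorphism type of $V_\epsilon$ determines $\epsilon$. \qed

\section{Contractible manifolds}\label{sec:contr}

\subsection{Definition of the manifolds}

Let $F$ be an annulus, with its handle attached at antipodal points so that $\Gamma$ is a smooth Legendrian knot. Then $T=N_F$ is a solid torus with core $\Gamma$. Every knot in $\Int T$ has a Legendrian representative. Composing $\delta^{-s}$, for $s$ large, with the map given by the Legendrian neighborhood theorem, we obtain a contact embedding $T\to\Int T$ onto a tubular neighborhood of this representative.

Let $\mathcal P$ be a non-empty set of odd primes. Choose a sequence $(\ell_k)_{k\geq1}$ in $\mathcal P$ in which each element appears infinitely often. Using the embeddings above, form a sequence of copies of $T$
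\[
T_1\subset T_2\subset T_3\subset\cdots
\]
such that
\begin{itemize}
\item the core of $T_{2k-1}$ is a Whitehead curve in $T_{2k}$,
\item the core of $T_{2k}$ is a connected closed braid with $\ell_k$ strands in $T_{2k+1}$.
\end{itemize}
We impose no condition on the framings. Let $M_{\mathcal P}$ be the union of the $T_i$.

By Lemma \ref{lem:compress}, the contact manifold $M_{\mathcal P}$ is exhausted by handlebodies, and in particular it is tight. Each inclusion $T_{2k-1}\subset T_{2k}$ is null-homotopic. So all homotopy groups of $M_{\mathcal P}$ vanish, and it is contractible.

\subsection{Topological types}

If a solid torus $R$ lies in the interior of a solid torus $R'$, the \emph{geometric index} $\ind(R,R')$ is the minimal number of intersection points of a core of $R$ with a meridian disc of $R'$. It equals $2$ for the Whitehead curve and $\ell$ for a closed braid with $\ell$ strands. By a theorem of Schubert \cite{S}, for three nested solid tori we have
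\begin{equation}\label{eq:schubert}
\ind(R,R'')=\ind(R,R')\ind(R',R'').
\end{equation}
The first half of the next proof is the argument of \cite{M2}.

\begin{lem}\label{lem:types}
Let $Y$ be a closed connected oriented $3$-manifold. If $Y\#M_{\mathcal P}$ and $Y\#M_{\mathcal Q}$ are homeomorphic, then $\mathcal P=\mathcal Q$.
\end{lem}

\begin{proof}
Homeomorphic $3$-manifolds are diffeomorphic, so we can work smoothly. Denote by $T_i$ and $T_i'$ the solid tori defining $M_{\mathcal P}$ and $M_{\mathcal Q}$.

Assume first that $M_{\mathcal P}$ and $M_{\mathcal Q}$ are diffeomorphic, and identify them. Let $\ell\in\mathcal P$. Choose $m$ with $T_1'\subset\Int T_m$, then $i>m$ such that $\ell$ divides $\ind(T_m,T_i)$, and then $n$ with $T_i\subset\Int T_n'$. By \eqref{eq:schubert}, $\ell$ divides $\ind(T_1',T_n')$. This index is a product of factors each equal to $2$ or to an element of $\mathcal Q$. Thus $\ell\in\mathcal Q$, and by symmetry $\mathcal P=\mathcal Q$.

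In general, form the connected sums inside $T_1$ and $T_1'$, and let $f:Y\#M_{\mathcal P}\to Y\#M_{\mathcal Q}$ be a diffeomorphism. For $i$ large, $f(Y\#T_i)$ contains $Y\#T_1'$ in its interior. So it is of the form $Y\#R$ for a compact submanifold $R\subset M_{\mathcal Q}$. By uniqueness of prime decompositions of compact orientable $3$-manifolds \cite[Chapter 3]{H}, $R$ is a solid torus.

Now $f$ maps $M_{\mathcal P}\setminus\Int T_i$ onto $M_{\mathcal Q}\setminus\Int R$. The meridian of $T_i$ generates the kernel of $H_1(\partial T_i)\to H_1(Y\#T_i)$, and the same holds for $R$. So $f$ takes meridians to meridians, and its restriction extends over the solid tori to a homeomorphism $M_{\mathcal P}\to M_{\mathcal Q}$. We conclude by the first case.
\end{proof}

\subsection{Proof of Theorem \ref{teo:point}}

The manifolds $M_{\mathcal P}$ and $\R^3$ are contractible and exhausted by handlebodies, so they satisfy condition 2 of Theorem \ref{teo:class}. With Example \ref{ex:R4}, we get that $SM_{\mathcal P}$ is symplectomorphic to the standard $\R^4$.

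Let $Y$ be a closed connected contact $3$-manifold. The standard $\R^3$ is the complement of a point in the standard $S^3$, so $Y\#\R^3$ is contactomorphic to $Y\setminus\{pt\}$. By Corollary \ref{coro:sum}, $S(Y\#M_{\mathcal P})$ is exact symplectomorphic to $S(Y\setminus\{pt\})$.

There are uncountably many sets $\mathcal P$. By Lemma \ref{lem:types} the manifolds $Y\#M_{\mathcal P}$ are pairwise non-homeomorphic, and taking $Y=S^3$ shows the same for the $M_{\mathcal P}$. \qed

\end{document}
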